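\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}[1]{{}^{*}\!#1}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ax}{\mathsf{Ax}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}

\title[Automorphisms of torsion-free hyperbolic groups]{The conjugacy problem for automorphisms of torsion-free hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F10, 20F67, 20E36.}

\begin{document}

\begin{abstract}
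We solve the conjugacy problem in $\Out(\Gamma)$ and $\Aut(\Gamma)$ for every torsion-free hyperbolic group $\Gamma$, and the isomorphism problem for the groups $\Gamma\rtimes\Z$. The proof combines acylindrical splittings of mapping tori with G\"odel's completeness theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The conjugacy problem in $\Out(\Gamma)$ asks for an algorithm that classifies the outer automorphisms of a group $\Gamma$ up to change of coordinates. Equivalently, one wants to decide whether two mapping tori $\Gamma\rtimes\Z$ are isomorphic compatibly with their projections to $\Z$. For surface groups this is the classification of fibred $3$-manifolds, carried out by Hemion \cite{Hem}. It is conjectured that the problem is solvable for every torsion-free hyperbolic group; see the introduction of Dahmani--Touikan \cite{DT}.

Most of the literature concerns free groups. It covers irreducible and atoroidal automorphisms \cite{Sel95,Los,Dah}, linearly growing ones \cite{CL,KLV}, unipotent polynomially growing ones \cite{FH}, and rank three \cite{DFMT}. Lustig \cite{Lus} outlined an approach to all of $\Out(F_n)$. For other hyperbolic groups the closest work is \cite{DT}. When $\Gamma$ is residually finite, that paper reduces the problem to four algorithmic hypotheses on polynomially growing mapping tori and their subgroups. The hypotheses have been verified in some cases where the polynomial part grows at most linearly \cite{DT,DT2}. A torsion-free hyperbolic group that is not residually finite has recently been announced \cite{OAI}.

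We prove the conjecture with no assumption on growth, on the number of ends, or on finite quotients. We also solve the isomorphism problem for the mapping tori themselves.

\begin{theorem}\label{thm:iso}
There is an algorithm whose input consists of finite presentations of torsion-free hyperbolic groups $\Gamma,\Gamma'$, automorphisms $\Phi,\Phi'$ of them, and finite tuples $W_1,\dots,W_m$ in $G=\Gamma\rtimes_\Phi\Z$ and $W'_1,\dots,W'_m$ in $G'=\Gamma'\rtimes_{\Phi'}\Z$, where $m\ge0$. It decides whether some isomorphism $G\to G'$ sends each $W_j$ to a conjugate of $W'_j$. The same holds for isomorphisms that commute with the projections to $\Z$.
\end{theorem}

\begin{theorem}\label{thm:conj}
For every torsion-free hyperbolic group $\Gamma$, the conjugacy problem is solvable in $\Out(\Gamma)$ and in $\Aut(\Gamma)$, uniformly in a finite presentation of $\Gamma$.
\end{theorem}

The geometric idea comes from the proof of the Farrell--Jones conjecture for these groups by Bestvina, Fujiwara and Wigglesworth \cite{BFW,BFW2}. Relative hyperbolicity reduces matters to polynomial growth. There the mapping torus splits, and the splitting becomes acylindrical on passing to the skeleton of a transverse covering. Skeletons are due to Guirardel \cite{Gui} and were developed as trees of cylinders in \cite{GL11}. They give canonical splittings of linearly growing free-by-cyclic groups in \cite{AM,DT2}. Our use of the JSJ decomposition follows the outline of \cite{DT}, and as in \cite{FH,DT2} the last step is linear algebra.

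The algorithm computes none of these splittings. We use them to show that two mapping tori which are isomorphic in some model of set theory are really isomorphic. Non-isomorphism therefore always has a formal proof, for which one can search. Nonstandard models have long been used in a similar spirit in commutative algebra \cite{vdDS}. The method gives no explicit bound on the running time.

Section \ref{sec:background} collects the results we quote and states the main result in terms of models, as Theorem \ref{main}. That theorem is proved in Section \ref{sec:proof}. In Section \ref{sec:algorithms} we deduce Theorems \ref{thm:iso} and \ref{thm:conj}.

\section{Background}\label{sec:background}

A \emph{mapping torus} is a group $G$ with a nonzero homomorphism $\chi\colon G\to\Z$ whose kernel $\Gamma$, the \emph{fibre}, is torsion-free hyperbolic. The fibre may be trivial or cyclic. We write $G^{(k)}=\chi^{-1}(k\Z)$. Abelian subgroups of $G$ are free of rank at most two.

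A \emph{$G$-tree} is a simplicial tree, not a point, with a minimal action of $G$ without inversions. It is \emph{cyclic} if its edge stabilizers are infinite cyclic. An action is \emph{$r$-acylindrical} if the fixed set of each nontrivial element has diameter at most $r$. For such an action of a torsion-free group, the commensurator of a hyperbolic element is cyclic. The commensurator of a nontrivial elliptic element $t$ preserves the bounded set of points fixed by some nontrivial power of $t$. Hence \emph{a non-cyclic subgroup that commensurates one of its infinite cyclic subgroups is elliptic}.

\begin{lemma}\label{lem:fibre}
Suppose $\Gamma$ is non-elementary and $T$ is a $G$-tree with virtually abelian edge stabilizers. Then $\Gamma$ acts minimally and cocompactly, and every vertex or edge stabilizer $G_x$ is a mapping torus whose fibre $\Gamma_x$ is quasiconvex in $\Gamma$.
\end{lemma}

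\begin{proof}
If the normal subgroup $\Gamma$ were elliptic it would act trivially and be virtually abelian. So it has a minimal subtree, which is $G$-invariant and $\Gamma$-cocompact. Thus $\chi(G_x)\ne0$. The edge groups of $\Gamma$ are trivial or cyclic, so they and the vertex groups are quasiconvex.
\end{proof}

In particular, non-cyclic mapping tori are one-ended.

\begin{lemma}\label{lem:cross}
Suppose $\Gamma$ is non-elementary and $S,S'$ are cyclic $G$-trees. Then the edge stabilizers of $S$ are elliptic in $S'$.
\end{lemma}

\begin{proof}
Fix a base vertex in each tree. For an oriented edge $e$, consider the elements of $\Gamma$ that move the base vertex to the far side of $e$. Since $\Gamma_e=1$, this set has finite coboundary in a Cayley graph of $\Gamma$. It therefore defines a nonempty proper clopen set $U_e\subset\partial\Gamma$, independent of the base vertex, and $gU_e=U_{ge}$ for $g\in G$.

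Suppose $t\in G_e$, with $e\subset S$, is hyperbolic in $S'$, and let $e'$ point forward along its axis. The coboundaries associated with the edges $t^ne'$ have bounded diameter and leave every ball. So the diameter of $t^nU_{e'}$ tends to zero as $n\to\infty$, and that of its complement tends to zero as $n\to-\infty$. After reversing $e$ if necessary, $t^nU_{e'}\subset U_e$ for some $n$, and hence for all $n$. The complement of $U_e$ is then a single point. But $\partial\Gamma$ has no isolated points.
\end{proof}

We use the classical uniform algorithms for hyperbolic groups. Hyperbolicity of a presentation can be certified \cite{Pap}. One can then solve the word, conjugacy and root problems, test for torsion, test membership in virtually cyclic subgroups, and compute generators for centralizers of finite sets \cite{BH,DG}. We also need the following.

\begin{theorem}[{\cite[Theorem 4]{DG}}]\label{thm:DG}
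Given two hyperbolic groups, possibly with torsion, each with a finite list of finite tuples, one can decide whether an isomorphism sends each tuple to a conjugate of the corresponding tuple. One can also compute generators for the group of automorphisms sending each tuple to a conjugate of itself.
\end{theorem}

\subsection{Models}\label{sec:models}
We will apply a fixed finite list of theorems inside a model of set theory. These are the general results quoted or proved in this paper that do not themselves mention models. Fix a finite set $\Ax$ of axioms of ZFC that proves them, and let $M$ be any model of $\Ax$.

Objects of $M$ are called \emph{internal}. The natural numbers of $M$ begin with the usual ones. These, and the finite objects they encode, are called \emph{standard}. A distance is \emph{finite} if it is standard. A true statement need not hold in $M$. However, a terminating computation runs identically in $M$, so an algorithm whose correctness is provable from $\Ax$ gives the same answer inside and outside $M$ on a standard input.

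If $G$ is finitely presented, $\s G$ denotes the group with the same presentation in $M$. Its elements are words of possibly nonstandard length. For a finitely generated $H\le G$, we write $\s H$ for the internal subgroup with the same generators. We record four consequences of the remark on algorithms.

\begin{enumerate}[(M1)]
\item If $G$ is a mapping torus, then $\s G$ is a mapping torus in $M$, and $G$ embeds in $\s G$ as the subgroup of standard elements.
\item A quasi-isometric embedding between hyperbolic groups is certified by a finite check, by the local-to-global principle for quasigeodesics. So the two meanings of $\s H$ agree if $H\le G$ is abelian, or is a mapping torus with quasiconvex fibre. Also, if $1\ne c\in\Gamma$ and $c^m$ is conjugate in $\s\Gamma$ to a standard element, then $m$ is standard, by comparison of stable lengths.
\item Let $T$ be as in Lemma \ref{lem:fibre}. The finite graph of groups $T/G$ defines an internal $\s G$-tree $\s T$. Membership in edge groups is decidable, so reduced words stay reduced and $T$ is a subtree of $\s T$. The quotient graphs agree, and the stabilizer of $x\in T$ is $\s G_x$.
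\item For a coset $\Lambda=b+L$ in a finitely generated abelian group put $\s\Lambda=b+\s L$. This operation commutes with products, intersections, and images and preimages under affine maps. In particular, $\s\Lambda_1\cap\s\Lambda_2\ne\emptyset$ implies $\Lambda_1\cap\Lambda_2\neq\emptyset$.
\end{enumerate}

Given mapping tori $(G,\chi)$ and $(G',\chi')$, we let $(\xi,\xi')$ stand for either $(\chi,\chi')$ or $(0,0)$. The two choices correspond to the two parts of Theorem \ref{thm:iso}. Here is the form in which we prove it.

\begin{theorem}\label{main}
Let $G,G'$ be mapping tori with finite tuples $W_j,W'_j$, $1\le j\le m$. Suppose there is an internal isomorphism $\theta\colon\s G\to\s G'$ with $\xi'\theta=\xi$ that sends each $W_j$ to a conjugate of $W'_j$. Then there is an isomorphism $G\to G'$ with the same properties.
\end{theorem}

\subsection{Growth and relative hyperbolicity}\label{sec:growth}
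We call a mapping torus \emph{polynomial} if the length of each conjugacy class of $\Gamma$ grows at most polynomially under the monodromy. This property passes to $G^{(k)}$ and to sub-mapping tori with quasiconvex fibre. The \emph{rank} of $G$ is the number of factors in a Grushko decomposition of $\Gamma$. The vertex groups of a cyclic $G$-tree as in Lemma \ref{lem:fibre} have smaller rank than $G$, since their fibres are proper free factors.

\begin{theorem}[\cite{Sel97,Lev,CT}]\label{thm:poly}
Let $G$ be polynomial with non-elementary fibre.
\begin{enumerate}[(i)]
\item If $\Gamma$ is one-ended, some $G^{(k)}$ acts on a tree, possibly a point, whose edge stabilizers are virtually $\Z^2$ and whose vertex stabilizers have central elements outside $\Gamma$.
\item Otherwise some $G^{(k)}$ has a cyclic tree.
\end{enumerate}
\end{theorem}

For (i), a power of the monodromy preserves the JSJ splitting of $\Gamma$, is inner on the non-surface vertex groups, and acts by homeomorphisms on the surfaces. There are no pseudo-Anosov pieces, and one refines along the reducing curves. For (ii), the top stratum of a relative train track map is not exponential, and one collapses the lower strata. Compare \cite{BFW2}.

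\begin{theorem}[Dahmani--Krishna \cite{DK}]\label{thm:DK}
A mapping torus that is not polynomial is hyperbolic relative to a finite, possibly empty, family of polynomial sub-mapping tori with nontrivial quasiconvex fibres.
\end{theorem}

In a torsion-free relatively hyperbolic group a subgroup is \emph{elementary} if it is cyclic or parabolic. Each nontrivial element lies in a unique maximal elementary subgroup, and these subgroups are malnormal.

\begin{theorem}[{Guirardel--Levitt \cite[\S3 and Theorem 9.9]{GL15}}]\label{thm:JSJ}
Let $G$ be one-ended, torsion-free and hyperbolic relative to a finite family $\cP$ of finitely generated proper subgroups. Let $\cH$ be a finite family of finitely generated subgroups. Then $G$ acts minimally on a bipartite tree, possibly a point, in which $\cP\cup\cH$ is elliptic and all stabilizers are nontrivial and finitely generated. The vertices of one type have distinct maximal elementary stabilizers. The other vertex groups are non-elementary, and are either flexible quadratically hanging or rigid.

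For a rigid vertex group $R$, let $\cQ_R$ consist of the incident edge groups and the conjugates of members of $\cP\cup\cH$ contained in $R$. If $R$ acts on an $\R$-tree with elementary arc stabilizers and with $\cQ_R$ elliptic, then $R$ fixes a point.
\end{theorem}

The last assertion is \cite[Theorem 9.9]{GL15} applied to $R$, which is hyperbolic relative to its nontrivial intersections with maximal parabolic subgroups. That theorem turns an action without a fixed point into an elementary splitting of $R$ relative to $\cQ_R$. If $G$ is a mapping torus there are no flexible vertices, since two crossing curves on the surface would contradict Lemma \ref{lem:cross}. This was observed in \cite{Dah,DT}.

\subsection{Transverse coverings}\label{sec:skeleton}
Let $S$ be a $G$-tree whose edge stabilizers are all infinite cyclic, or all virtually $\Z^2$. The edges with stabilizers in one commensurability class form a subtree, called a \emph{cylinder}. Its stabilizer is the commensurator of that class. Distinct cylinders share at most a point, so they form a transverse covering. Its \emph{skeleton} is the bipartite tree whose vertices are the cylinders and the points lying in at least two cylinders, with edges given by containment. The skeleton is minimal, and it depends only on the family of elliptic subgroups of $S$ \cite{Gui,GL11}.

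\section{Proof of Theorem \ref{main}}\label{sec:proof}

For polynomial mapping tori we prove a stronger statement, which keeps track of conjugating elements and is suited to induction. We state it first, reduce the theorem to it in \S\ref{sec:reduction}, and prove it in the rest of the section.

\begin{definition}
A \emph{system} from $G$ to $G'$ has as unknowns an isomorphism $\theta\colon G\to G'$ with $\xi'\theta=\xi$ and finitely many elements $\gamma_i\in G'$. It consists of finitely many conditions of two kinds:
\begin{itemize}
\item \emph{equations} $\theta(g)=\gamma_i\,g'\gamma_j^{-1}$, with given $g\in G$ and $g'\in G'$;
\item \emph{slides} $\gamma_i^{-1}\gamma_j\in A$, with a given nontrivial abelian subgroup $A\le G'$.
\end{itemize}
For each slide and each element $a'$ of a basis of $A$, the system must contain the equations $\theta(a)=\gamma_ia'\gamma_i^{-1}$ and $\theta(a)=\gamma_ja'\gamma_j^{-1}$ for some $a\in G$.

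The \emph{parameter} of a solution lists the elements $\gamma_i^{-1}\gamma_j\in A$ for all slides and the integers $\xi'(\gamma_i)$ for all $i$. It lies in a free abelian group $B$ of finite rank. An internal solution is \emph{realizable} if its parameter lies in $\s\Lambda$ for some coset $\Lambda\subset B$ all of whose elements are parameters of standard solutions.
\end{definition}

\begin{proposition}\label{prop:poly}
If $G$ and $G'$ are polynomial, then every internal solution of a system from $G$ to $G'$ is realizable.
\end{proposition}

We use realizability through (M4). Suppose the parameters of finitely many realizable solutions, together with some auxiliary internal integers, satisfy standard affine conditions. Then they lie in $\s\Lambda$ for a standard coset $\Lambda$ whose elements satisfy the same conditions and come from standard solutions.

\subsection{Reduction to polynomial growth}\label{sec:reduction}
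If both groups are polynomial, Proposition \ref{prop:poly} applies to the equations $\theta(W_j)=\gamma_jW'_j\gamma_j^{-1}$. So, by symmetry, assume $G$ is not polynomial, and let $\cP$ be given by Theorem \ref{thm:DK}.

Let $Y$ be the cusped graph of $(G,\cP)$: a Cayley graph, based at $o$, with a combinatorial horoball attached to each coset of each member of $\cP$ \cite{GM}. It is locally finite and hyperbolic, and $G$ acts freely on its vertices. Let $\s Y$ be the same construction in $M$. The vertices of $\s Y$ at finite distance from $o$ are exactly those of $Y$.

\begin{claim}
The graph $\s Y$ is $\delta$-hyperbolic for a standard $\delta$. In particular, in $M$ the group $\s G$ is hyperbolic relative to $\{\s P: P\in\cP\}$.
\end{claim}

\begin{proof}[Proof of Claim]
Combinatorial horoballs are uniformly hyperbolic, and become simply connected when loops of length at most five are filled \cite[\S3]{GM}. Thus $\s Y$ becomes simply connected when loops of length at most some standard $\ell$ are filled. A ball of standard radius is either a translate of a ball in $Y$ or lies at nonstandard depth in a horoball. So all such balls are $\delta_0$-hyperbolic for one standard $\delta_0$. The Cartan--Hadamard theorem \cite[Theorem A.1]{Cou} needs this only for one radius, an explicit function of $\delta_0$ and $\ell$, and gives a global constant that is also explicit.
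\end{proof}

\begin{claim}\label{cl:elem}
\begin{enumerate}[(i)]
\item A subgroup of $G$ contained in an internal elementary subgroup of $\s G$ is elementary.
\item Let $H\le G$ be nontrivial, finitely generated and not parabolic, with centralizer $C$. If $k\in\s G$ and $k^{-1}Hk\subset G$, then $k\in\s C\cdot G$.
\item If $D$ is maximal elementary in $G$, then $\s D$ is maximal elementary in $\s G$ and $G\cap\s D=D$. Two such groups $D_1,D_2$ are conjugate if $\s D_1,\s D_2$ are.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
(i) A loxodromic $g\in G$ satisfies $d(o,g^{2n}o)>d(o,g^no)+100\delta$ for some standard $n$, so it is loxodromic in $\s Y$. Thus a subgroup of $G$ inside an internal parabolic subgroup has no loxodromics, and is parabolic. A subgroup inside an internal cyclic group is abelian, hence elementary.

(ii) Multiply $k$ on the left by an element of $\s C$ so that $o$ is a point of $\s C\cdot o$ nearest to $ko$. The generators of $H$ move $o$ and $ko$ a finite distance, so they move all vertices of a geodesic $[o,ko]$ by at most some standard $r$. The vertices of $Y$ moved at most $r$ have bounded depth, since $H$ is not parabolic. They lie within bounded distance of $C\cdot o$, since the generating tuple has only finitely many conjugates of bounded length. By the choice of $k$, the geodesic therefore has finite length, and $k$ is standard.

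(iii) For parabolic $D$, maximality and the conjugacy statement follow from the previous claim. For loxodromic $D$ they follow from (ii) with $H=D$. Finally, $G\cap\s D$ is elementary by (i), so it equals $D$.
\end{proof}

Let $P'$ be a polynomial mapping torus. The image of any internal embedding $\s P'\to\s G$ is elementary. This is clear if $P'$ has nontrivial centre. In general it follows by induction on rank from Theorem \ref{thm:poly} and (M3): the vertex groups have elementary images and the edge groups are nontrivial, so all of them map into one maximal elementary subgroup, which is malnormal. Hence $G'$ is not polynomial either, and everything above applies to it, with a family $\cP'$ and a cusped graph $Y'$. Applying the same observation to the members of $\cP$ and $\cP'$, which are not cyclic, we see that $\theta$ matches the maximal parabolic subgroups of $\s G$ with those of $\s G'$.

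Apply Theorem \ref{thm:JSJ} with $\cH=\{\langle W_j\rangle\}$. For each maximal parabolic subgroup that is not a vertex group, attach a new leaf with that stabilizer to the vertex it fixes. Call the resulting tree $J$, and define $J'$ likewise. A rigid vertex group $R$ and an elementary vertex group $D$ are adjacent exactly when $R\cap D\ne1$, and then $R\cap D$ is the edge group.

The next claim is the Bestvina--Paulin argument \cite{Bes,Pau}, with one nonstandard action in place of a sequence of actions.

\begin{claim}\label{cl:limit}
Let a rigid vertex group $R$ of $J$ act by internal isometries on $X$. Assume that either $X$ is an internal tree and edge stabilizers in $R$ are abelian, or $X=\s Y'$ and the action is through $\theta$. Suppose every element of every group in $\cQ_R$ moves some vertex a finite distance. Then some vertex is moved a finite distance by every element of $R$.
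\end{claim}

\begin{proof}[Proof of Claim]
Choose a vertex $y$ minimizing the maximal displacement $\lambda$ by a finite generating set of $R$, and suppose $\lambda$ is nonstandard. Consider the vertices within a standard multiple of $\lambda$ from $y$, with the pseudometric given by the real number infinitely close to $d/\lambda$. This space is $0$-hyperbolic and has midpoints, so its Hausdorff completion is an $\R$-tree. The group $R$ acts on it, without a fixed point by the choice of $\lambda$. For any isometry $g$ and vertex $x$ of $X$,
\[
d(y,g^2y)\le d(y,gy)+d(x,gx)+O(\delta).
\]
So the elements of the groups in $\cQ_R$ are elliptic in the $\R$-tree. These groups are finitely generated, so they are elliptic.

Let $H\le R$ fix an arc. Choose vertices $p,q$ representing distinct points of the arc, and a vertex $x$ at the middle of $[p,q]$. Elements of $H$ move $p$ and $q$ by an infinitesimal fraction of $d(p,q)$. Up to an error $O(\delta)$ they act as translations on the middle part of $[p,q]$. Hence every commutator of two elements of $H$ moves $x$ by at most a standard $r=O(\delta)$; see \cite{Pau,BS}.

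If $X$ is a tree, these commutators fix an edge at $x$, so $[H,H]$ is elementary. If $X=\s Y'$ and $x$ has depth greater than $r$, they preserve a horoball, so $[H,H]$ is elementary by Claim \ref{cl:elem}(i). If $x$ has depth at most $r$, there are only finitely many commutators, so $[H,H]$ is finite, hence trivial. In all cases $H$ is abelian or normalizes a nontrivial elementary subgroup. Thus $H$ is elementary, contradicting Theorem \ref{thm:JSJ}.
\end{proof}

\begin{claim}\label{cl:D}
For each elementary vertex group $D$ of $J$, the group $\theta(\s D)$ is conjugate to $\s D'$ for an elementary vertex group $D'$ of $J'$.
\end{claim}

\begin{proof}[Proof of Claim]
We may assume that $D$ is not parabolic. Collapse the edges of $J$ not adjacent to the orbit of $D$ to get a cyclic $G$-tree $S$. Let $G'$ act on $\s S$ through $\theta^{-1}$. Parabolic subgroups and the groups $\langle W'_j\rangle$ are elliptic. The non-parabolic elementary vertex groups of $J'$ are elliptic by Lemma \ref{lem:cross}, applied in $M$. By Claim \ref{cl:limit}, a rigid vertex group of $J'$ preserves the ordinary simplicial tree formed by the vertices at finite distance from some vertex. By Theorem \ref{thm:JSJ} it is elliptic too.

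So there is an equivariant map from the vertices of $J'$ to those of $\s S$. It is not constant, since the generators of $G'$ generate $\s G'$ in $M$. Hence some edge group of $J'$ fixes an edge of $\s S$. If $D'$ is the adjacent elementary vertex group, then $\s D'$ meets a conjugate of $\theta(\s D)$ nontrivially. Both are maximal elementary, so they are equal.
\end{proof}

By symmetry and Claim \ref{cl:elem}(iii), this gives a bijection between the orbits of elementary vertices. The same part of Claim \ref{cl:elem} has a further consequence.
\begin{equation}\label{eq:std}
\parbox{0.85\linewidth}{An internal conjugate of $\s D'$ that contains a nontrivial element of $G'$ is a conjugate of $\s D'$ by an element of $G'$.}
\end{equation}

\begin{claim}
For each rigid vertex group $R$ of $J$ there is $k\in\s G'$ such that $\rho(x)=k^{-1}\theta(x)k$ is an isomorphism from $R$ to a rigid vertex group $R'$ of $J'$ that matches the incident edge groups.
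\end{claim}

\begin{proof}[Proof of Claim]
The $\theta$-image of an element of a group in $\cQ_R$ is parabolic or conjugate to a standard element. So Claim \ref{cl:limit} gives a vertex of $\s Y'$ moved a finite distance by each element of $\theta(R)$. Its depth is standard, since $R$ is not elementary. It is thus a translate of a vertex of $Y'$ by some $k$, and $\rho(R)\subset G'$.

Let $R$ act on $J'$ through $\rho$. Edge stabilizers are elementary by Claim \ref{cl:elem}(i). The groups in $\cQ_R$ lying in elementary vertex groups are elliptic by Claim \ref{cl:D} and \eqref{eq:std}. The others are sent to standard conjugates of groups $\langle W'_j\rangle$ by Claim \ref{cl:elem}(ii). Hence $\rho(R)$ lies in a vertex group $R'$, necessarily rigid.

In the same way $\theta^{-1}$ gives an embedding $\rho'$ of $R'$ in a rigid vertex group $R_1$ of $J$. The composite $\rho'\rho$ is conjugation by an element of $\s G$, which is standard by Claim \ref{cl:elem}(ii). So $\rho'\rho(R)$ is a rigid vertex group contained in $R_1$, and equals it. Thus $\rho'$ and $\rho$ are isomorphisms. They match the edge groups by Claim \ref{cl:D} and \eqref{eq:std}.
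\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The last two claims, applied to $\theta$ and $\theta^{-1}$, identify the graphs $J/G$ and $J'/G'$. Choose representatives $R_a,D_b$ of the vertex groups of $J$. Choose corresponding groups $R'_a,D'_b$ and conjugators $k_a,k_b$. We get standard isomorphisms $\rho_a\colon R_a\to R'_a$ and internal isomorphisms $\theta_b\colon\s D_b\to\s D'_b$.

Represent each edge $e$ from $a$ to $b$ by the group $E_e=R_a\cap u_eD_bu_e^{-1}$ with $u_e\in G$, and choose $u'_e\in G'$ with $\rho_a(E_e)=R'_a\cap u'_eD'_bu_e'^{-1}$. By malnormality, $k_a^{-1}\theta(u_e)k_b=u'_e\delta_e^{-1}$ for some $\delta_e\in\s D'_b$. Therefore
\begin{align}
\theta_b(u_e^{-1}xu_e)&=\delta_e\,\bigl(u_e'^{-1}\rho_a(x)u'_e\bigr)\,\delta_e^{-1}\qquad(x\in E_e),\label{eq:edge}\\
\xi'(\delta_e)&=\xi'(u'_e)-\xi(u_e)+n_a-n_b,\label{eq:height}
\end{align}
where $n_a=\xi'(k_a)$ and $n_b=\xi'(k_b)$. As $x$ runs over finite generating sets, \eqref{eq:edge} is a system from $D_b$ to $D'_b$.

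Suppose a nontrivial tuple $W_j$ is conjugate into $D_b$. By \eqref{eq:std}, after standard conjugations $W_j$ lies in $D_b$ and $W'_j$ lies in $D'_b$. By malnormality, $\theta_b(W_j)$ is conjugate to $W'_j$ within $\s D'_b$. Add these equations to the system.

Proposition \ref{prop:poly} and (M4) give standard solutions of all these systems which satisfy \eqref{eq:height} for some standard integers $n_a,n_b$. Together with the $\rho_a$ they define an isomorphism of graphs of groups, and so an isomorphism $G\to G'$. It carries $\xi$ to $\xi'$ by \eqref{eq:height}. Each remaining nontrivial tuple is non-parabolic and conjugate into some $R_a$. Its image under $\rho_a$ is conjugate to $W'_j$ in $G'$ by Claim \ref{cl:elem}(ii).
\end{proof}

\subsection{Canonical acylindrical trees}\label{sec:trees}
Models play no role in this subsection. Call a mapping torus \emph{Seifert} if it has nontrivial centre. Equivalently, some $G^{(k)}$ is a product $\Gamma\times\Z$. This holds whenever $\Gamma$ is elementary. It also holds whenever $G$ commensurates $\langle t\rangle$ with $\chi(t)\ne0$, because then each generator commutes with a power of $t$. In the next three lemmas $\Gamma$ is non-elementary.

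A cyclic $G$-tree is \emph{good} if the commensurator of each edge stabilizer is elliptic. It is \emph{starlike} if its edges can be invariantly oriented so that, for each edge $e$ from $u$ to $v$:
\begin{enumerate}[(S1)]
\item $G_v$ is not cyclic, and $G_e$ meets the stabilizer of every other edge at $v$ trivially;
\item either $G_u$ is cyclic, or the commensurator of $G_e$ in $G_u$ is not cyclic.
\end{enumerate}
For a cyclic $G$-tree $S$, let $S^c$ be the skeleton with all edges of non-cyclic stabilizer collapsed. Part (i) below is our version of the acylindricity argument in \cite{BFW}.

\begin{lemma}\label{lem:star}
\begin{enumerate}[(i)]
\item $S^c$ is a point or a good, $2$-acylindrical $G$-tree.
\item If $S$ is good, then $S^c$ is starlike and has the same elliptic subgroups as $S$.
\item If $S$ is starlike, then $S^c=S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The stabilizer of a surviving edge $(C,v)$ lies in the commensurability class defining the cylinder $C$. So all edges fixed by a nontrivial element meet at the image of one cylinder. The commensurator $N$ of the class fixes that vertex.

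(ii) If $(C,v)$ is collapsed, then $N\cap G_v$ is not cyclic and fixes only $v$ in $S$. As $N$ is elliptic, $N\le G_v$. So at most one edge at $C$ is collapsed, and no new elliptic subgroups appear. Orient the remaining edges away from $C$. Then (S1) and (S2) hold.

(iii) By (S1), each cylinder is a set of edges with a common initial vertex $u$, and their terminal vertices lie in several cylinders. If $u$ lies in only one cylinder, the skeleton replaces $u$ by that cylinder. Otherwise the skeleton has one additional edge from the cylinder to $u$, which is collapsed by (S2).
\end{proof}

In particular, a non-cyclic subgroup that commensurates one of its infinite cyclic subgroups is elliptic in every good tree.

The vertex groups of a cyclic $G$-tree $S$ determine a free factor system of $\Gamma$. By Grushko's theorem, such systems satisfy the descending chain condition. Call a vertex $v$ \emph{refinable} if $G_v$ has a good tree in which the incident edge groups are elliptic. Refining $S$ at such a vertex strictly decreases the free factor system. If $S$ is good, so is the refinement, by the preceding paragraph.

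\begin{lemma}\label{lem:good}
If $G$ has a good tree, then it has a unique starlike tree whose vertex groups are elliptic in every good tree. This tree has no refinable vertex.
\end{lemma}

\begin{proof}
Take a good tree with minimal free factor system. By Lemma \ref{lem:star} we may assume that it is starlike. It has no refinable vertex. Let $S$ be another good tree, which we may take to be acylindrical. If a vertex group were not elliptic in $S$, its minimal subtree would make the vertex refinable, by Lemma \ref{lem:cross}. For uniqueness, two trees as in the statement have the same elliptic subgroups, hence the same skeleton. Now apply Lemma \ref{lem:star}(iii).
\end{proof}

A $G$-tree is \emph{toric} if it is bipartite, with black and white vertices, and:
\begin{enumerate}[(T1)]
\item edge groups and white vertex groups are virtually $\Z^2$, while black vertex groups have nontrivial centre and are not virtually abelian;
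\item distinct edges at a black vertex have non-commensurable stabilizers;
\item the groups of distinct neighbours of a white vertex have non-commensurable centres.
\end{enumerate}
White vertices have finite valence. The centre of a black vertex group is infinite cyclic and meets $\Gamma$ trivially. The folding in the next proof is analogous to the passage to efficient Dehn twists in \cite{CL}.

\begin{lemma}\label{lem:toric}
\begin{enumerate}[(i)]
\item A toric tree is $4$-acylindrical, and $G$ has at most one.
\item Suppose $G$ acts on a tree with virtually $\Z^2$ edge groups, and each vertex group commensurates one of its cyclic subgroups not contained in $\Gamma$. Then $G$ is Seifert or has a toric tree.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each edge group at a black vertex virtually contains the centre, since $G$ has no $\Z^3$. So the intersection of two of them is commensurable with the centre. A segment of length five has two black interior vertices at distance two, and so has trivial stabilizer by (T3).

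It follows that the black vertex groups are the maximal subgroups that have nontrivial centre and are not virtually abelian. By (T2), the white vertices correspond to the commensurability classes of subgroups $\Z^2$ virtually contained in two black vertex groups, and adjacency is virtual containment. This describes the tree in terms of $G$.

(ii) A subgroup $E$ that is not virtually abelian commensurates at most one class of cyclic groups $\langle t\rangle$ with $\chi(t)\ne0$. Indeed, $E\cap\Gamma$ contains two non-commuting elements. If both commute with $t$ and $t'$, where $\chi(t)=\chi(t')$, then $t^{-1}t'\in\Gamma$ is trivial. We call this class the \emph{direction} of $E$.

If $G$ fixes a point it is Seifert. Otherwise take the skeleton of the minimal subtree, with the cylinders white. White vertex groups normalize maximal cyclic subgroups of $\Gamma$, so they are virtually $\Z^2$. They are pairwise non-commensurable. Black vertex groups are not virtually abelian, and have directions. At each white vertex, fold together the edges leading to black vertices of the same direction. The quotient is a tree with the same white vertices, and each new black vertex group commensurates the common direction of the vertices that were identified. If $G$ fixes a point it is Seifert. Otherwise the minimal subtree has finitely generated vertex groups by Lemma \ref{lem:fibre}. So its black vertex groups have nontrivial centre, and it is toric.
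\end{proof}

The three properties of being Seifert, having a toric tree, and having a good tree exclude one another. Indeed, a non-cyclic Seifert group is elliptic in any acylindrical tree. In a good tree each vertex group of a toric tree thus has a unique fixed point, and adjacent vertex groups have the same one.

The \emph{canonical tree} $T_G$ is the toric tree or the tree of Lemma \ref{lem:good}, when one exists. Its definition does not involve $\chi$, and its vertices are determined by their stabilizers. So any isomorphism of groups $G\to G'$ induces an equivariant isomorphism $T_G\to T_{G'}$. In particular, $G$ acts on the canonical tree of $G^{(k)}$, and each of the three properties passes from $G^{(k)}$ to $G$.

\begin{lemma}\label{lem:tri}
A polynomial mapping torus is Seifert or has a canonical tree.
\end{lemma}

\begin{proof}
We induct on rank, replacing $G$ by $G^{(k)}$ when convenient. If $\Gamma$ is one-ended, apply Theorem \ref{thm:poly}(i) and Lemma \ref{lem:toric}(ii). Otherwise we may assume that $\Gamma$ is non-elementary and $G$ has a cyclic tree. Choose one, $S$, with minimal free factor system. If its skeleton is a point, then $G$ is Seifert. If $S^c$ is not a point, it is good.

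In the remaining case every edge group of the skeleton is non-cyclic. Let $v\in S$ lie in two cylinders. Each edge group of $S$ at $v$ has non-cyclic commensurator in $G_v$, so it is elliptic in any good $G_v$-tree. As $v$ is not refinable, $G_v$ has no good tree. By induction $G_v$ is Seifert or has a toric tree. In the latter case, refine the skeleton at $v$ by this tree. This is possible because the commensurators just mentioned are elliptic in it.

Now every vertex group commensurates one of its cyclic subgroups not contained in $\Gamma$, and every edge group contains $\Z^2$. Collapse the edges whose groups are not virtually abelian. The two ends of such an edge have the same direction, so the new vertex groups still have directions. Lemma \ref{lem:toric}(ii) applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:poly}}
Define the \emph{complexity} of a polynomial mapping torus to be $0$ if it is Seifert, and its rank otherwise. The groups $G^{(k)}$ have the same complexity as $G$, and the vertex groups of $T_G$ have smaller complexity. A group has \emph{unique roots} if $x^a=y^a$ with $a\ne0$ implies $x=y$. We prove the following by induction on $n$, for polynomial $G,G'$ of complexity at most $n$. The induction takes place outside $M$.
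\begin{enumerate}[(a)]
\item If $G$ is not Seifert, then $\s T_G$ is the canonical tree of $\s G$ in $M$.
\item For some standard $k$, the group $\s G^{(k)}$ has unique roots in $M$.
\item If $\s G$ has unique roots and $1\neq h\in G$ has cyclic centralizer in $G$, then its centralizer in $\s G$ is cyclic in $M$.
\item Every internal solution of a system from $G$ to $G'$ is realizable.
\end{enumerate}
Statement (d) implies:
\begin{enumerate}[(a)]
\item[(e)] Elements $h,h'\in G$ that are conjugate in $\s G$ are conjugate in $G$.
\end{enumerate}
To see this, take $G'=G$ with the equations $\theta(h)=\gamma_1h'\gamma_1^{-1}$ and $\theta(x)=\gamma_2x\gamma_2^{-1}$ for all generators $x$.

We need one more piece of notation. The equations of a system divide the indices into \emph{classes}, where $i$ and $j$ are in the same class if they are linked by a chain of equations. Choose a base index $i$ in each class. The equations of the class are then equivalent to formulas $\gamma_j=\theta(g_j)\gamma_ig'_j$ for the other indices, together with finitely many equations $\theta(h)=\gamma_ih'\gamma_i^{-1}$. These elements $h$ and $h'$ generate the \emph{marked groups} $H_i\le G$ and $H'_i\le G'$.

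\begin{claim}
Statements (a)--(d) hold for $n=0$.
\end{claim}

\begin{proof}[Proof of Claim]
For (b), take $G^{(k)}=\Gamma\times\Z$. For (c), in a Seifert group with unique roots every element is central or lies in a $\Z^2$. So only the case $G=\Z$ arises. We prove (d).

Suppose $G$ is abelian, so that $G'$ is abelian of the same dimension. All conditions on the matrix $\theta$ and the vectors $\gamma_i$ are affine, except invertibility. If $G=\Z$, or $\xi\neq0$, or some marked group is nontrivial, then the internal $\theta$ is triangular with diagonal entries $\pm1$ in suitable standard bases. This is an affine condition that implies invertibility, so (M4) applies. Otherwise there are no slides, the parameter is zero, and any isomorphism extends to a solution.

Now suppose $G$ is not abelian. The centres of $\s G$ and $\s G'$ embed in $\s\Z$ under $\chi$ and $\chi'$, and contain standard nontrivial elements. So $\theta(z)=z'$ for some nontrivial standard central elements $z,z'$. The groups $Q=G/\langle z\rangle$ and $Q'=G'/\langle z'\rangle$ are hyperbolic. We denote passage to these quotients by a bar. Let $N=\chi'(z')$ and let $\eta\colon Q'\to\Z/N$ be induced by $\chi'$. Then
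\[
G'=\{(q,r)\in Q'\times\Z : r\equiv\eta(q) \bmod N\}.
\]

Project the equations to $Q$ and $Q'$. For each slide with $\bar A$ finite, add the equation that fixes $\bar\gamma_i^{-1}\bar\gamma_j$ at its value in the given solution. Let $\cG$ be the group of tuples $(\beta,(b_i))$, with $\beta\in\Aut(Q')$ and $b_i\in Q'$, such that $\beta(g')=b_ig'b_j^{-1}$ for each of these equations $\bar\theta(g)=\bar\gamma_ig'\bar\gamma_j^{-1}$. It acts simply transitively on their solutions, by
\[
(\bar\theta,\bar\gamma_i)\longmapsto(\beta\bar\theta,\ \beta(\bar\gamma_i)b_i).
\]
The group $\cG$ is an extension of an automorphism group as in Theorem \ref{thm:DG} by the product of the centralizers of the marked groups. So one can decide whether a solution exists and compute generators of $\cG$. Hence there is a standard solution in the quotient, and the internal version of $\cG$ has standard generators.

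Let $\cG_1\le\cG$ be defined by the conditions $\eta\beta=\eta$, $\eta(b_i)=0$, and $b_i^{-1}b_j\in\bar A$ for each slide. The last condition is automatic if $\bar A$ is finite. If $\bar A$ is infinite, it has finite index in its centralizer $C$, and the condition describes a point stabilizer for the action $c\mapsto b_i^{-1}\beta(c)b_j$ on $C/\bar A$. So, in $M$, the index of $\cG_1$ is standard. By Schreier's lemma it has standard generators and standard coset representatives. In particular, the $\cG_1$-orbit of the given solution contains a standard one.

The group $\cG_1$ preserves $\eta\bar\theta$ and the $\eta(\bar\gamma_i)$. It translates $\bar\gamma_i^{-1}\bar\gamma_j\in\bar A$ by the homomorphism $b_i^{-1}b_j$. We obtain a coset $\bar\Lambda\subset\prod\bar A$ such that $\s\bar\Lambda$ contains the given values $(\bar\gamma_i^{-1}\bar\gamma_j)$. Each element of $\bar\Lambda$ comes from a standard solution in the quotient with the given $\eta\bar\theta$ and $\eta(\bar\gamma_i)$.

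To lift such a solution we must choose $\omega=\chi'\theta\in\operatorname{Hom}(G,\Z)$, integers $r_i=\chi'(\gamma_i)$, and the values $a_{ij}\in A$ of the slides. The conditions are
\begin{gather*}
\omega(z)=N,\qquad \omega\equiv\eta\bar\theta,\qquad r_i\equiv\eta(\bar\gamma_i)\pmod N,\\
\omega(g)=r_i+\chi'(g')-r_j,\qquad \chi'(a_{ij})=r_j-r_i,\qquad (\bar a_{ij})\in\bar\Lambda,
\end{gather*}
together with $\omega=\chi$ if $\xi\ne0$. They are affine and have an internal solution, so (M4) gives realizability.
\end{proof}

For the inductive step, let $G$ have complexity $n>0$ and put $T=T_G$.

\begin{claim}
Statements (a) and (b) hold for $G$.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose $T$ is toric. Conditions (T1) and (T3) are verified by finite computations. Condition (T2) says that, at a black vertex $v$, the finitely many $\Gamma_v$-orbits of edges give a malnormal family of cyclic subgroups of $\Gamma_v$. This is decidable. So $\s T$ is toric, and hence canonical.

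Suppose $T$ is starlike. Condition (S2) passes to $\s T$, since a non-cyclic commensurator contains $\Z^2$. We check (S1) for a standard edge $e$ with terminal vertex $v$. By induction, choose $k$ so that $\s V$ has unique roots, where $V=G_v^{(k)}$, and so that every edge group contains an element with $\chi=k$. Any edge of $\s T$ at $v$ has the form $ge_1$, with $e_1$ standard and $g\in\s V$. Suppose its stabilizer meets $\s G_e$ nontrivially.

Take $t\in G_e$ and $t_1\in G_{e_1}$ with $\chi(t)=\chi(t_1)=k$. Then $gt_1g^{-1}=t$ by uniqueness of roots. By (e) for $V$, we have $g_0t_1g_0^{-1}=t$ for some $g_0\in V$, and then $g_0e_1=e$ by (S1) in $T$. Also by (S1), the centralizer of $t$ in $V$ is cyclic. By (c) so is its centralizer in $\s V$, and it is generated by $t$ because $\chi(t)=k$. Hence $gg_0^{-1}$ fixes $e$, and $ge_1=e$. Thus $\s T$ is starlike, and so good.

Let $S$ be the canonical tree of $\s G$ in $M$. It remains to show that each vertex group $G_v$ is elliptic in $S$. The edge groups of $T$, and hence its cyclic vertex groups, are elliptic by Lemma \ref{lem:cross}. If $G_v$ is non-cyclic Seifert or has a toric tree, then $\s G_v$ has no good tree, and so is elliptic.

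Otherwise $T_{G_v}$ is cyclic, and its vertex groups are elliptic in $S$ by (a) for $G_v$. Map its vertices equivariantly to $S$. Since $S$ is $2$-acylindrical, adjacent vertices have images at distance at most two. So $G_v$ preserves the ordinary tree formed by the vertices of $S$ at finite distance from the image. If it had no fixed point there, its minimal subtree would make $v$ refinable, contrary to Lemma \ref{lem:good}. This proves (a).

For (b), choose $k$ so that every $\s G_v^{(k)}$ has unique roots and every edge group contains an element with $\chi=k$. In the toric case, arrange also that each black $G_v$ has a central element $t_v$ with $\chi(t_v)=k$ that fixes all edges at $v$. Then each edge group of $\s G^{(k)}$ is closed under taking roots in the adjacent vertex groups. For cyclic edge groups this follows from uniqueness of roots. At a black vertex the inclusion is $\Gamma_e\times\langle t_v\rangle\le\Gamma_v\times\langle t_v\rangle$ with $\Gamma_e$ maximal cyclic. At a white vertex $w$ it is an equality, since $\Gamma_w$ fixes the neighbours of $w$ by (T3).

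So if $x^a=y^a$ is elliptic, then $x$ and $y$ fix a common vertex. If it is hyperbolic, they lie in a cyclic group by acylindricity. In both cases $x=y$.
\end{proof}

\begin{claim}\label{cl:centre}
If $1\ne h\in G$ is elliptic, then the centre of its fixed set in $\s T$ lies in $T$. Statement (c) holds for $G$.
\end{claim}

\begin{proof}[Proof of Claim]
The fixed set has diameter at most four and contains a standard vertex. So it suffices to show the following: if $v$ is a standard fixed vertex other than the centre, then the edge at $v$ pointing towards the centre is standard. This edge is fixed by the centralizer of $h$ in $\s G_v$. Write it as $ge$ with $e$ standard and $g\in\s G_v$, and put $a=g^{-1}hg\in\s G_e$.

We first arrange that $a$ is standard. If $G_e$ is cyclic, this follows from $\chi(a)=\chi(h)$. If $v$ is white, all edges at $v$ are already standard. If $v$ is black, write $G_e=\langle c\rangle\rtimes\langle t\rangle$ with $c\in\Gamma$, and $a=c^mt^l$. Then $l$ is standard. If $t^l$ inverts $c$, multiply $g$ by a power of $c$ to make $m\in\{0,1\}$. Otherwise take $z\in G_e$ central in $G_v$, with $\chi(z)=r\chi(t)\ne0$. Then $a^rz^{-l}=c^{mr+m_0}$ with $m_0$ standard. This element is conjugate to $h^rz^{-l}$ in $\s G_v$. Since $\Gamma_v\times\langle z\rangle$ has finite index in $G_v$, it is conjugate in $\s\Gamma_v$ to a standard element. So $m$ is standard by (M2).

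By (e) for $G_v$, we have $a=g_0^{-1}hg_0$ with $g_0\in G_v$. Then $g_0g^{-1}$ centralizes $h$, so $ge=g_0e$ is standard.

For (c), a hyperbolic element has cyclic centralizer by acylindricity. The centralizer of an elliptic element fixes a standard vertex, by what we have just shown, and induction applies there.
\end{proof}

It remains to prove (d). Fix an internal solution $(\theta,(\gamma_i))$. By (a), we may assume that neither group is Seifert and that there is a $\theta$-equivariant isomorphism $f\colon\s T\to\s T'$, where $T'=T_{G'}$. Use $f$ to identify the quotient graphs. We regard $G$ and $G'$ as groups of loops $g_0e_1g_1\cdots e_lg_l$ in the two graphs of groups. We write $\iota_e,\iota'_e$ for the inclusions of the edge groups at the initial vertex $o(e)$.

Conjugating $\theta$ by an element of $\s G'$, and multiplying all $\gamma_i$ on the left by that element, shifts all $\xi'(\gamma_i)$ by the same amount. Such a shift is also produced by a power of a fixed standard element, so it does not affect realizability. By \cite{Bas} we may therefore assume that $\theta$ and $f$ come from an isomorphism of graphs of groups. This consists of internal isomorphisms $\theta_v,\theta_e$ of the vertex and edge groups and elements $\delta_e\in\s G'_{o(e)}$ with
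\begin{equation}\label{eq:bass}
\theta_{o(e)}(\iota_ex)=\delta_e\,\iota'_e(\theta_ex)\,\delta_e^{-1}.
\end{equation}
The map $\theta$ extends to all paths by $g\mapsto\theta_v(g)$ and $e\mapsto\delta_e\,e\,\delta_{\bar e}^{-1}$.

\begin{claim}
We may assume that every $\theta_e$ is standard.
\end{claim}

\begin{proof}[Proof of Claim]
We can change $\theta_e$ by an inner automorphism without changing $\theta$, by adjusting $\delta_e$ and $\delta_{\bar e}$. This settles the cases where $G_e$ is cyclic or a Klein bottle group. Let $G_e=\Z^2$. Lift $e$ to $T$ and conjugate so that $f(e)$ is standard. The white endpoint of $e$ has finite valence, so $f$ sends its neighbours to standard vertices. Each of these neighbours has a nontrivial central element with standard image, as in the Seifert case. By (T3), powers of two of them generate a finite index subgroup of $G_e$. So the matrix $\theta_e$ is standard.
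\end{proof}

Call $\gamma\in\s G'$ \emph{anchored} if $\gamma^{-1}f(x)\in T'$ for some vertex $x\in T$. If one $\gamma_i$ in a class is anchored, then all are.

\begin{claim}
We may assume that every $\gamma_i$ is anchored and that the group $A$ of every slide is elliptic.
\end{claim}

\begin{proof}[Proof of Claim]
Let $i$ be a base index. The map $\gamma_i^{-1}f$ intertwines the actions of $H_i$ and $H'_i$. If $H_i$ has a nontrivial elliptic element, then $\gamma_i$ is anchored by Claim \ref{cl:centre}, applied in $G$ and in $G'$. Otherwise $H_i$ is free. If it is not cyclic, take two elements with distinct axes. The projection of one axis to the other is a bounded segment with standard endpoints, and likewise in $T'$. So again $\gamma_i$ is anchored.

If $H'_i=\langle u\rangle$ with $u$ hyperbolic, then $\gamma_i^{-1}f$ maps axis to axis. Hence $\gamma_i=\tilde\gamma_iu^m$ with $\tilde\gamma_i$ anchored and $m\in\s\Z$. If $H_i=1$, no slide involves the class and $\gamma_i$ is unconstrained. Without changing the parameter we may then take $\gamma_i=u^m$, where $u$ is standard and $\chi'(u)$ generates $\chi'(G')$, and put $\tilde\gamma_i=1$.

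Thus for every index $\gamma_j=\tilde\gamma_ju_j^{m_j}$. Here $\tilde\gamma_j$ is anchored, $u_j$ is standard (possibly trivial), and $m_j$ depends only on the class. Changing the exponents $m_j$ class by class preserves all the equations.

Suppose the group $A$ of a slide from $i$ to $j$ is not elliptic. Its centralizer $C$ is cyclic and contains $u_i$ and $u_j$. The element $a=\tilde\gamma_i^{-1}\tilde\gamma_j$ lies in $\s C$ and moves standard vertices a finite distance, so it is standard. Replace the slide by the equation $\tilde\gamma_j=\tilde\gamma_ia$. This produces a system for $(\theta,(\tilde\gamma_j))$ of the required form.

A solution of the new system, together with integers $m_j$ satisfying the affine conditions $u_i^{-m_i}au_j^{m_j}\in A$, gives a solution of the old one. The old parameter is an affine function of the new parameter and the $m_j$. By (M4), it suffices to realize the new solution.
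\end{proof}

By duplicating unknowns, we may assume that each index occurs in at most one slide. For each $i$ choose standard vertices $x_i,x'_i$ with $\gamma_i^{-1}f(x_i)=x'_i$. For a slide from $i$ to $j$, apply Claim \ref{cl:centre} to a basis element of $A$ and to the corresponding element of $G$. This lets us choose $x_i=x_j$ and $x'_i=x'_j$, with $x_i'$ fixed by $A$. Represent $x_i$ and $x'_i$ by standard paths $p_i$ and $p'_i$, ending at a vertex $v_i$ of the quotient graph, using equal paths for equal vertices. Then
\begin{equation}\label{eq:frame}
\gamma_i=\theta(p_i)\,\zeta_i\,p_i'^{-1},\qquad \zeta_i\in\s G'_{v_i}.
\end{equation}
A slide becomes the slide $\zeta_i^{-1}\zeta_j\in p_i'^{-1}Ap'_i$ in $G'_{v_i}$.

An equation becomes $\theta(w)=\zeta_iw'\zeta_j^{-1}$ for standard paths $w,w'$, which we take to be reduced. By the normal form theorem they cross the same edges, say $w=g_0e_1\cdots e_lg_l$ and $w'=g'_0e_1\cdots e_lg'_l$, and there are $y_r\in\s G'_{e_r}$ with
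\begin{equation}\label{eq:ladder}
\theta(g_r)=\lambda_r\,g'_r\,\mu_r^{-1}\qquad(0\le r\le l).
\end{equation}
Here $\lambda_0=\zeta_i$, $\mu_l=\zeta_j$, and
\begin{equation}\label{eq:rungs}
\delta_{e_r}^{-1}\mu_{r-1}=\iota'_{e_r}(y_r),\qquad \delta_{\bar e_r}^{-1}\lambda_r=\iota'_{\bar e_r}(y_r)\qquad(1\le r\le l).
\end{equation}
Conversely, \eqref{eq:ladder} and \eqref{eq:rungs} imply the equation. Fix an abelian subgroup $A_e$ of finite index in each $G'_e$. After moving standard coset representatives across the edges of $w'$, we may assume $y_r\in\s A_{e_r}$.

We now have a system from $G_v$ to $G'_v$ for each vertex $v$. Its unknowns are $\theta_v$ and those $\delta_e,\zeta_i,\lambda_r,\mu_r$ that lie at $v$. Its equations are \eqref{eq:ladder} and the instances of \eqref{eq:bass} for generators of the edge groups. Its slides are the original ones and those given by \eqref{eq:rungs}, with groups $\iota'_e(A_e)$. We also include the equations that the definition requires for the slides. They hold for our internal solution, by \eqref{eq:bass} and because $A_e$ is abelian.

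By induction, the internal solutions at the vertices are realizable. Two kinds of condition link them. First, the two slides in \eqref{eq:rungs} must have the same value $y_r$. Second, $\xi'\theta=\xi$ must hold on a finite generating set of $G$. Since $\xi'\theta_v=\xi$ on each vertex group, the latter is an affine condition on the integers $\xi'(\delta_e)$.

Any standard solutions at the vertices that satisfy these affine conditions define, together with the $\theta_e$, an isomorphism of graphs of groups. By \eqref{eq:frame} they give a standard solution of the original system, whose parameter is an affine function of theirs. By (M4) the given internal solution is realizable. This proves (d), and with it Proposition \ref{prop:poly}. \qed

\section{Algorithms}\label{sec:algorithms}

The completeness theorem now turns Theorem \ref{main} into the algorithms announced in the introduction.

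\begin{proof}[Proof of Theorem \ref{thm:iso}]
For a given input, let $\sigma$ be the sentence asserting that the required isomorphism exists. It is an existential arithmetical sentence. A witness consists of words defining two mutually inverse homomorphisms and the conjugators, together with derivations of the necessary relations. Search in parallel for a witness and for a proof of $\neg\sigma$ from $\Ax$. The finite set $\Ax$ does not depend on the input.

By the reflection theorem \cite[Chapter IV]{Kun}, $\Ax$ holds in some level $V_\alpha$ of the cumulative hierarchy with $\alpha>\omega$ a limit ordinal. So its arithmetical consequences are true, and either search gives the correct answer if it stops.

If the second search never stops, then $\Ax\cup\{\sigma\}$ is consistent. By G\"odel's completeness theorem it has a model $M$. Theorem \ref{main} shows that $\sigma$ is true, so the first search stops.
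\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
Let $\Phi,\Psi\in\Aut(\Gamma)$, and let $t,t'$ be the stable letters of their mapping tori. An isomorphism commuting with the projections to $\Z$ is given by $\alpha\in\Aut(\Gamma)$ and an assignment $t\mapsto gt'$ with $g\in\Gamma$, subject to
\[
\alpha\Phi\alpha^{-1}(x)=g\Psi(x)g^{-1}\qquad(x\in\Gamma).
\]
So one exists exactly when $\Phi$ and $\Psi$ are conjugate in $\Out(\Gamma)$. They are conjugate in $\Aut(\Gamma)$ exactly when some such isomorphism sends $t$ to $t'$. After composing with an inner automorphism, this is the same as sending $t$ to a conjugate of $t'$. Both questions are decided by Theorem \ref{thm:iso}.
\end{proof}

\end{document}
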